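\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newenvironment{proof}{\noindent{\bf Proof}\hspace{.1in}}{\hspace*{\fill}$\Box$\medskip}
\newenvironment{proofof}[1]{\noindent{\bf Proof of #1}\hspace{.1in}}{\hspace*{\fill}$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\pr}{{\mathbb P}}
\newcommand{\cp}{{\mathcal P}}
\newcommand{\cb}{{\mathcal B}}
\newcommand{\app}{{\rm app}}
\newcommand{\eps}{\epsilon}

\title{Random lattice polygons\\ with a fixed knot type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Self-avoiding polygons in the cubic lattice with a prescribed knot type are a standard model for ring polymers with frozen topology. Kesten's pattern and ratio limit theorems do not cover them, because the local surgery in his proof may change the knot. Here we study them using cores and freely attached pieces, which have analogues in the theory of random graphs.

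We prove the ratio limit theorem for unknotted polygons. We show that every unknotted pattern appears at least of order $n^{2/3}$ times in almost every $n$-edge polygon of any fixed knot type, which proves Millett's slipknot conjecture for the cubic lattice. We also show that a knot with $f$ prime factors is more likely than the unknot by a factor of order at least $n^{2f/3}$; the conjectured order is $n^f$.
\end{abstract}

\section{Introduction}
\label{sec.intro}

For a knot type $K$, write $\cp_n(K)$ for the set of $n$-edge self-avoiding polygons in $\Z^3$ of type $K$, taken up to translation, and put $p_n(K)=|\cp_n(K)|$. We denote the unknot by $0$. What does a uniformly random member of $\cp_n(K)$ look like, and how do the numbers $p_n(K)$ compare as $n$ and $K$ vary?

When the knot type is left free there are two basic tools, both due to Kesten~\cite{kesten}. The pattern theorem says that each admissible local configuration occurs in almost all long walks or polygons. The ratio limit theorem says that the total number $p_n$ of polygons satisfies $p_{n+2}/p_n\to\mu^2$, where $\mu$ is the connective constant. See~\cite{ms93} for an account, and~\cite{madras99,ratio26} for other lattice clusters. From the pattern theorem, Sumners and Whittington~\cite{sw88} and Pippenger~\cite{pip89} deduced that unknots are exponentially rare.

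Much less is known once the knot type is fixed. The limit
\[ \mu_0=\lim_{n\to\infty}p_n(0)^{1/n} \]
exists~\cite{sw88,pip89}, and concatenation gives $\liminf p_n(K)^{1/n}\geq\mu_0$ for each $K$~\cite{ssw92}. The \emph{knot entropy conjecture}~\cite{otjw98} predicts that $p_n(K)/p_n(0)$ grows like $n^{f(K)}$, where $f(K)$ is the number of prime factors of $K$; for recent discussion and numerical work see~\cite{cdssu26,jot26}. Beaton et al.~\cite{beaton24} proved this order of growth, together with a pattern theorem for unknots, for polygons confined to the $2\times1$ tube. Millett~\cite{millett} conjectured that almost all long unknotted polygons contain slipknots, and Chapman~\cite{chapman} proved the analogue for random knot diagrams. For $\Z^3$ itself we know of no earlier proof that $p_{n+2}(0)/p_n(0)$ converges, that almost all unknots contain slipknots, or that $p_n(K)/p_n(0)\to\infty$ for any $K$. We prove all three statements.

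Our results on smoothness and appearances parallel those of McDiarmid~\cite{mcd12}, who built on~\cite{bcr08,msw05} to study random graphs from a minor-closed class. He splits a graph into its 2-core and the trees attached to it. For a fixed core the ratio of consecutive counts is explicit, and this turns a growth constant into a ratio limit. He also separates the pieces that may be added freely from those that can occur only boundedly often. We shall see that polygons of fixed knot type have similar features.

\subsection{The model}
\label{subsec.model}

A \emph{polygon} is a cycle in the nearest-neighbour graph on $\Z^3$. Its length is even, and so all lengths $n$ below are even. Knot types are unoriented ambient isotopy classes. The sum $K\# J$ may depend on a choice of orientations, and our statements hold for each choice. For prime $J$, let $f_J(K)$ be the number of prime factors of $K$ of type $J$; this is well defined by Schubert's unique factorisation theorem~\cite{schubert}.

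We write $R_n\in_u\cp_n(K)$ when $R_n$ is uniformly distributed on $\cp_n(K)$. As for graph classes, we say that $K$ has \emph{growth constant} $\gamma$ if $p_n(K)^{1/n}\to\gamma$, and that $K$ is \emph{smooth} if $p_{n+2}(K)/p_n(K)$ tends to a finite positive limit. That limit is then $\gamma^2$.

A \emph{plaquette} is a unit square of the lattice. It is a \emph{kink} of the polygon $P$ if exactly three of its edges lie in $P$. It is a \emph{slot} of $P$ if exactly one of its edges lies in $P$ and its other two vertices are not on $P$. Let $a(P)$ and $b(P)$ be the numbers of slots and of kinks, so that $a(P)\leq4n$ and $b(P)\leq n$ when $P$ has length $n$.

To \emph{switch} a slot or a kink is to replace the edge set of $P$ by its symmetric difference with that of the plaquette. A slot becomes a kink and the length rises by~2, or a kink becomes a slot and the length falls by~2. The polygon is pushed across a disc which otherwise misses it, so the knot type is unchanged. These are the length-changing moves of the BFACF algorithm, see~\cite{ms93}. Kinks will play the part of the leaves of a graph.

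\subsection{Overview of main results}
\label{subsec.overview}

We sketch the results here, and state them in full in Section~\ref{sec.results}. The starting point is that, whatever the knot type, almost every polygon has linearly many kinks. No surgery is needed for this. Polygons with few kinks have growth rate at most about $2+\sqrt5$, and $\mu_0$ is a little larger.

Removing kinks leaves a core, and counting over cores shows that every knot type with a growth constant is smooth. In particular
\[ p_{n+2}(0)/p_n(0)\to\mu_0^2 \quad\mbox{ as } n\to\infty. \]

Next, every polygon has at least of order $n^{2/3}$ places on its outer surface where a large pattern may be attached. The kinks let us pay for the extra length at a bounded cost per pattern. Attaching unknotted patterns gives an appearances theorem, and attaching knotted ones gives
\[ p_n(K)\geq c_K\, n^{2f(K)/3}\,p_n(0) \quad\mbox{ for large } n. \]
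This does not settle the knot entropy conjecture: see Section~\ref{sec.concluding}.

\section{Statement of main results}
\label{sec.results}

We begin with smoothness, then turn to appearances of patterns, and lastly compare different knot types.

\subsection{Smoothness and kinks}

\begin{theorem}\label{thm.smooth}
There is a constant $\delta>0$ such that the following hold for each knot type $K$, with $R_n\in_u\cp_n(K)$.
\begin{description}
\item{(a)} $\pr(b(R_n)<\delta n)=e^{-\Omega(n)}$.
\item{(b)} The ratios $\phi_n=p_{n+2}(K)/p_n(K)$, defined for large $n$, are bounded and satisfy $\phi_{n+2}\geq\phi_n-O(1/n)$.
\item{(c)} If $K$ has a growth constant $\gamma$ then $K$ is smooth, and $a(R_n)/b(R_n)\to\gamma^2$ in probability.
\end{description}
In particular the unknot is smooth, and part (c) holds for it with $\gamma=\mu_0$.
\end{theorem}

\noindent\emph{The probability of being unknotted}\quad
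Let $\pi_n=p_n(0)/p_n$. It was known that $\pi_n^{1/n}\to\mu_0/\mu<1$. Theorem~\ref{thm.smooth} and the ratio limit theorem for all polygons (Theorem~7.3.4 of~\cite{ms93}) give the sharper statement $\pi_{n+2}/\pi_n\to(\mu_0/\mu)^2$. The numbers of slots and kinks are the `atmospheres' used in~\cite{jr08} to estimate growth constants numerically, and part (c) shows that a single long random unknot gives a consistent estimate of $\mu_0$.

\subsection{Appearances theorem}

Let $e_1,e_2,e_3$ be the unit coordinate vectors. A \emph{pattern} is a polygon $Q$ that contains the edge $e_*$ from the origin to $e_1$, together with a box
\[ B=[-s,s]\times[-s,s]\times[0,s] \]
containing $Q$, where $s$ is a positive integer. The \emph{type} of the pattern is the knot type of $Q$. Let $Q^*$ be the path obtained from $Q$ by deleting $e_*$ and adding the two edges which go down from its ends.

An \emph{appearance} of $Q$ in a polygon $P$ is an orientation-preserving symmetry $g$ of the lattice such that the edges of $P$ with an end in $gB$ are exactly those of $gQ^*$. Let $\app_Q(P)$ be the number of appearances. A knotted pattern can appear only boundedly often in a polygon of given type (Lemma~\ref{lem.limited}). All other patterns appear often.

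\begin{theorem}\label{thm.app}
Let $K$ be a knot type, let $R_n\in_u\cp_n(K)$, and let $Q$ be an unknotted pattern. Then there is an $\alpha>0$ such that
\[ \pr\big(\app_Q(R_n)\leq\alpha n^{2/3}\big)=e^{-\Omega(n^{2/3})}. \]
\end{theorem}

\noindent\emph{Slipknots}\quad
Call a subpath of $P$ a $J$-\emph{arc} if it lies in an axis-parallel box, meets the boundary of the box just in its two ends, and gives a knot of type $J$ when closed up along that boundary. Other parts of $P$ may enter the box. For non-trivial $J$, a \emph{slipknot of type} $J$ is a $0$-arc which contains a $J$-arc.

\begin{corollary}\label{cor.slip}
Let $K$ be a knot type, for example the unknot, and let $J$ be a non-trivial knot type. There is an $\alpha>0$ such that, with probability $1-e^{-\Omega(n^{2/3})}$, the polygon $R_n\in_u\cp_n(K)$ contains at least $\alpha n^{2/3}$ disjoint slipknots of type $J$.
\end{corollary}

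The knot type of an open arc is often defined instead by closing it to a random distant point. The corollary holds with that convention too, since the arcs in our pattern may be given straight tails as long as we wish.

\subsection{Comparing knot types}

\begin{theorem}\label{thm.compare}
For all knot types $K$ and $L$ there is a $c>0$ such that
\[ p_n(K\# L)\geq c\,n^{2f(L)/3}\,p_n(K) \quad\mbox{ for all sufficiently large } n. \]
\end{theorem}

Thus each non-trivial knot is eventually far more common than the unknot, and no knot type is the most common one for infinitely many $n$. The proof has enough uniformity to say more.

\begin{theorem}\label{thm.mode}
For each $n$, let $K_n$ be a knot type maximising $p_n(K)$. For each prime knot type $J$ there is a $c>0$ such that $f_J(K_n)\geq c\,n^{2/3}$ for all sufficiently large $n$.
\end{theorem}

\subsection{Plan of the rest of the paper}

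Section~\ref{sec.prelims} contains the estimates on kinks and the construction for attaching patterns. In Section~\ref{sec.smooth} we introduce the core and prove Theorem~\ref{thm.smooth}. Theorem~\ref{thm.app} and its corollary are proved in Section~\ref{sec.app}, and Theorems~\ref{thm.compare} and~\ref{thm.mode} in Section~\ref{sec.compare}. We end with some remarks on what remains open.

\section{Preliminary general results}
\label{sec.prelims}

\subsection{Polygons with few kinks}

The first two lemmas count restricted families of walks, in the tradition of Fisher and Sykes~\cite{fs59}. We use two published facts about the square lattice. Its connective constant $\mu_2$ satisfies $\mu_2>2.62$, by Conway and Guttmann~\cite{cg93} (see~\cite{jensen04} for a better bound). Also the number $q_m$ of $m$-edge polygons in $\Z^2$, up to translation, satisfies $q_m^{1/m}\to\mu_2$ as $m\to\infty$ through even values, by Hammersley~\cite{ham61}. The bound on $\mu_2$ is our only input that rests on computer enumeration.

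\begin{lemma}\label{lem.mu0}
$\mu_0>2+\sqrt5$.
\end{lemma}

\begin{proof}
Take an $m$-edge polygon in $\Z^2$, with its vertices listed in a fixed cyclic order, and take integers $t_1,\ldots,t_m$ with sum $0$. Form a polygon in $\Z^3$ by following the planar polygon and making a straight vertical run of signed length $t_i$ at the $i$th vertex. This is self-avoiding and has length $m+\sum_i|t_i|$. It goes once round the cylinder over the planar polygon, so it is isotopic to a horizontal section of that cylinder and is unknotted. Different choices give different polygons up to translation.

Let $0<x<1$. Since $\sum_{t\in\Z}x^{|t|}=(1+x)/(1-x)$, we obtain
\[ \sum_n p_n(0)x^n\;\geq\;\sum_m q_m\left(\frac{x(1+x)}{1-x}\right)^{m}\pr(S_m=0), \]
where $S_m$ is a sum of $m$ independent variables, each taking the value $t$ with probability proportional to $x^{|t|}$. By the local limit theorem $\pr(S_m=0)$ has order $m^{-1/2}$. For $x=0.236$ we have $x(1+x)/(1-x)>0.3818$, and $2.62\times0.3818>1$. So the series diverges, and $\mu_0\geq1/0.236>4.237>2+\sqrt5$.
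\end{proof}

\begin{lemma}\label{lem.kinks}
There are constants $\delta>0$, $\lambda<\mu_0$ and $C_0$ such that, for each $n\geq6$, at most $C_0\lambda^n$ polygons of length $n$ (up to translation) have fewer than $\delta n$ kinks.
\end{lemma}

\begin{proof}
Consider walks from the origin which never immediately reverse a step. A \emph{U-turn} is a run of three steps $d,d',-d$ with $d'$ perpendicular to $d$. Give a walk the weight $y^j$ when it has $j$ U-turns, where $0<y<1$.

If the last two steps are equal, then one continuation goes straight on and four turn. If they are perpendicular, then one continuation goes straight on and four turn, with exactly one of these making a U-turn. Hence the total weight of the $n$-step walks is $O(\lambda(y)^n)$, where $\lambda(y)$ is the larger eigenvalue of
\[ \begin{pmatrix}1&4\\1&3+y\end{pmatrix}. \]
So the number of walks with fewer than $\delta n$ U-turns is $O((y^{-\delta}\lambda(y))^n)$. Now $\lambda(y)\to2+\sqrt5$ as $y\to0$. By Lemma~\ref{lem.mu0} we may choose $y$, and then $\delta$, so that $\lambda=y^{-\delta}\lambda(y)<\mu_0$.

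A polygon of length $n\geq6$, traversed from its lexicographically first vertex, gives such a walk. The walk determines the polygon up to translation, and its U-turns are distinct kinks.
\end{proof}

We keep $\delta$, $\lambda$ and $C_0$ fixed from now on, and note that they do not depend on a knot type.

\begin{lemma}\label{lem.step}
For each knot type $K$ and each $n\geq4$,
\[ p_n(K)\;\leq\;p_{n+2}(K)\;\leq\;(4/\delta)\,p_n(K)+C_0\lambda^{n+2}. \]
\end{lemma}

\begin{proof}
The highest horizontal plane that meets a polygon contains an edge of it, and the plaquette above such an edge is a slot. Switch the slot above the lexicographically first such edge. The new polygon has just one edge in its highest plane, so the operation can be undone. This gives the first inequality.

Switching matches slots at length $n$ with kinks at length $n+2$. Thus by Lemma~\ref{lem.kinks}
\[ 4n\,p_n(K)\geq\sum_{P\in\cp_n(K)}a(P)=\sum_{P\in\cp_{n+2}(K)}b(P)\geq\delta n\,\big(p_{n+2}(K)-C_0\lambda^{n+2}\big), \]
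which gives the second.
\end{proof}

\subsection{Attaching a pattern}

We shall find room for a pattern by bringing a large ball into contact with the polygon. The use of a projection to find many contacts is in the spirit of Madras~\cite{madras95}. The first lemma lets us treat the ball locally as an exact half-space. Distances are Euclidean.

\begin{lemma}\label{lem.ball}
For each $r$ there is an $R$ with the following property. For every open ball of radius $R$ with the origin on its boundary, there is a unit vector $\nu$ such that the ball contains all $y\in\Z^3$ with $|y|\leq r$ and $\nu\cdot y>0$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with radii $R_i\to\infty$ and centres $R_i\nu_i$, where we may assume that the unit vectors $\nu_i$ converge to some $\nu$. If $\nu\cdot y>0$ then $|y|^2<2R_i\,\nu_i\cdot y$ for large $i$, which says that $y$ lies in the $i$th ball. Only finitely many $y$ are involved, so $\nu$ has the required property for large $i$, a contradiction.
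\end{proof}

We need one more move. Suppose that a plaquette has two consecutive edges in $P$ and its fourth vertex is not on $P$. A \emph{flip} replaces these edges by the other two. It preserves both the length and the knot type.

\begin{lemma}\label{lem.edge}
Let $h\geq1$ and $r\geq h+5$, and let $\nu$ be a unit vector. Suppose that the polygon $P$ passes through the origin, and has no vertex $y$ with $|y|\leq r$ and $\nu\cdot y>0$. Then, after at most one flip within distance $4$ of the origin, there are an edge $yy'$ of $P$ and a unit lattice vector $d$ perpendicular to it such that
\begin{description}
\item{(i)} $|y|,|y'|\leq4$, $\ \nu\cdot y\geq-1$, $\ \nu\cdot y'\geq-1$ and $\nu\cdot d\geq1/\sqrt3$;
\item{(ii)} none of the points $y+td$, $y'+td$ for $t=1,\ldots,h$ is on $P$.
\end{description}
If a flip is made, the new vertex is $y$ or $y'$.
\end{lemma}

\begin{proof}
By reflecting we may assume that each coordinate $\nu_i$ is non-negative. Let $I$ be the set of indices $i$ for which $\nu_i$ is largest, so $\nu_i\geq1/\sqrt3$ for $i\in I$. Suppose that the conclusion fails. Let $w$ be any vertex of $P$ with $|w|\leq2$ and $\nu\cdot w=0$. We make two observations.

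(A) \emph{Both neighbours of $w$ along $P$ have the form $w-e_i$ with $i\in I$.} For $i\in I$ the point $w+e_i$ is not on $P$. If $w$ were joined to $w\pm e_j$ with $j\notin I$, then that edge would do, with $d=e_i$ for any $i\in I$, since $\nu_i-\nu_j>0$.

(B) \emph{If $w$ is joined to $v=w-e_i$, and $j\in I\setminus\{i\}$, then $v+e_j$ is on $P$ but is not joined to $v$.} If $v+e_j$ were not on $P$, then the edge $wv$ would do, with $d=e_j$. If $v+e_j$ were joined to $v$, we could flip so as to replace $v$ by $w+e_j$. The new edge from $w+e_j$ to $v+e_j$ would then do, again with $d=e_j$.

By (A) we may number the axes so that $1,2\in I$ and the origin is joined to $-e_1$ and $-e_2$. Suppose first that $I=\{1,2\}$. By (B) the point $e_2-e_1$ is on $P$ and is not joined to $-e_1$. This contradicts (A) for $w=e_2-e_1$.

So $I=\{1,2,3\}$. By (B), both $w_1=e_3-e_1$ and $w_2=e_3-e_2$ are on $P$, and neither is joined to the point directly below it. By (A), each is therefore joined to its neighbours in the directions $-e_1$ and $-e_2$. Hence $v=w_1-e_2=w_2-e_1$ is joined both to $w_1$ and to $w_2=v+e_1$. This contradicts (B) for $w=w_1$.
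\end{proof}

\begin{lemma}\label{lem.insert}
For each pattern $Q$, of type $J$ say, there are positive constants $c_0$, $r$ and $\ell$ such that every polygon $P$ of length $n$ has at least $c_0n^{2/3}$ vertices, called \emph{sites}, with the following properties. The sites are more than $2r$ apart. At each site we may alter $P$ within distance $r$ of the site so as to
\begin{itemize}
\item increase the length by $\ell$,
\item create an appearance of $Q$ within distance $r$ of the site, and
\item add a summand $J$ to the knot type, with whichever orientation we prescribe.
\end{itemize}
The alterations at any set of sites may be made simultaneously.
\end{lemma}

\begin{proof}
Let $B$ and $s$ be as in the definition of a pattern. Put $h=4s+2$ and $r=h+2s+5$, and take $R$ from Lemma~\ref{lem.ball}.

By the Loomis--Whitney inequality~\cite{lw49}, for some coordinate direction at least $n^{2/3}$ lattice lines in that direction contain a vertex of $P$. Choose greedily at least $c_0n^{2/3}$ of these lines, pairwise more than $2R+2r$ apart. Slide an open ball of radius $R$ in from infinity, with its centre on one of the chosen lines, until its boundary first meets a vertex of $P$. Take such a vertex as the site for that line. The sites are then more than $2r$ apart.

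Consider one site, and move it to the origin. The open ball contains no vertex of $P$, so by Lemma~\ref{lem.ball} we may apply Lemma~\ref{lem.edge}. Make the flip if there is one, and let $y,y',d$ be as given there. Let $g$ be the orientation-preserving lattice symmetry which takes $0$ to $y+hd$, takes $e_1$ to $y'+hd$, and takes the direction $e_3$ to $d$. Each lattice point $z$ of $gB$ satisfies
\[ |z|\leq4+h+2s\leq r \quad\mbox{ and }\quad \nu\cdot z\geq-1+h/\sqrt3-2s>0, \]
and $z$ is neither $y$ nor $y'$. So $gB$ misses $P$.

Delete the edge $yy'$, add the straight paths from $y$ to $y+hd$ and from $y'$ to $y'+hd$, and add the path $g(Q-e_*)$. The result is a polygon in which $g$ is an appearance of $Q$. The length has grown by $\ell=2h+|Q|-2$, where $|Q|$ is the length of $Q$.

The rectangle between the two straight paths meets $P$ only in $yy'$. So the alteration consists of pushing $yy'$ across this rectangle, which is an isotopy, and then tying $J$ inside a box that the rest of $P$ avoids. Thus it adds a summand $J$. Exchanging the names of $y$ and $y'$ reverses the orientation of this summand. Everything takes place within distance $r$ of the site, so different sites do not interfere.
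\end{proof}

Here is the double counting that goes with this construction. Let $N=\lceil c_0n^{2/3}\rceil$, let $1\leq j\leq N$, and let $\cb\subseteq\cp_n(K)$. For each $P\in\cb$ fix $N$ sites, and attach $Q$ at any $j$ of them, with orientations chosen so that the result always has the same type $K'$, a sum of $K$ and $j$ copies of $J$.

Suppose that each polygon so obtained has at most $t$ appearances of $Q$. To recover $P$ and the chosen sites, it is enough to name the $j$ new appearances, and for each to give the relative position of the site and the former edges within distance $r$ of it. Hence there is a constant $C_1$, depending only on $Q$, such that
\begin{equation}\label{eqn.count}
|\cb|\binom Nj\;\leq\;p_{n+\ell j}(K')\binom tj C_1^{\,j}.
\end{equation}

\subsection{Knotted patterns, and a bound on the ratios}

\begin{lemma}\label{lem.limited}
For each pattern $Q$ there is a constant $C_2$ such that any polygon $P$ has at least $\app_Q(P)/C_2$ appearances of $Q$ with pairwise disjoint boxes. If $Q$ is knotted and $P$ has type $K$, then $\app_Q(P)\leq C_2f(K)$; and if $Q$ has prime type $J$, then $\app_Q(P)\leq C_2f_J(K)$.
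\end{lemma}

\begin{proof}
The box of an appearance meets the boxes of only boundedly many others, which gives the first statement. Enlarge each of a family of disjoint boxes by $1/3$ on every side. We get disjoint balls, each meeting $P$ in one arc knotted like $Q$. Each ball gives a summand of $K$, and the rest follows from unique factorisation.
\end{proof}

\begin{lemma}\label{lem.prime}
For each prime knot type $J$ there are $c_J>0$ and $\ell$ such that, for all $K$ and all $n\geq4$,
\[ p_{n+\ell}(K\# J)\;\geq\;\frac{c_J\,n^{2/3}}{f_J(K)+1}\;p_n(K). \]
\end{lemma}

\begin{proof}
Every knot type is realised by a lattice polygon, and by choosing an edge in its lowest plane we obtain a pattern $Q$ of type $J$. Apply~(\ref{eqn.count}) with $\cb=\cp_n(K)$ and $j=1$. By Lemma~\ref{lem.limited} we may take $t=C_2(f_J(K)+1)$, with $C_2$ an integer.
\end{proof}

\begin{lemma}\label{lem.ratio}
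Let $A=4/\delta+1$. For each knot type $K$ we have $\liminf_n p_n(K)^{1/n}\geq\mu_0$, and
\[ p_n(K)\leq p_{n+2}(K)\leq A\,p_n(K) \quad\mbox{ for all sufficiently large } n. \]
\end{lemma}

\begin{proof}
The first statement is in~\cite{ssw92}; it also follows from Lemma~\ref{lem.prime} by induction on $f(K)$. Since $\lambda<\mu_0$, it shows that $C_0\lambda^{n+2}\leq p_n(K)$ for large $n$. Now use Lemma~\ref{lem.step}.
\end{proof}

\section{Smoothness and the core: proof of Theorem~\ref{thm.smooth}}
\label{sec.smooth}

Fix $K$. Part (a) of the theorem follows at once from Lemmas~\ref{lem.kinks} and~\ref{lem.ratio}. For the other parts it is convenient to count the polygons of type $K$ and length $n$ that pass through the origin, without identifying translates. Their number is $N_n=np_n(K)$. Put $\rho_n=N_{n+2}/N_n$. By Lemma~\ref{lem.ratio}, for large $n$ we have $1\leq\rho_n\leq2A$, and so $\rho_n=\phi_n+O(1/n)$.

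\subsection{Counting polygons with a given core}

Unlike the leaves of a graph, neighbouring kinks and slots may obstruct one another. We therefore use only a random set of them. Mark each plaquette of the lattice independently with probability $1/2$. Call a plaquette \emph{active} if it is marked, shares no vertex with another marked plaquette, and does not contain the origin. Each plaquette not containing the origin is active with the same probability $q>0$, and the event that it is active depends only on the marks within a bounded distance.

For now fix the marks. For a polygon $P$ through the origin, let $u=u(P)$ and $k=k(P)$ be the numbers of active slots and active kinks. The \emph{core} of $P$ is the polygon obtained by switching all the active kinks.

The active plaquettes are vertex-disjoint, so switching one does not affect whether another is a slot or a kink. Thus the core passes through the origin, has the same type as $P$, is at least half as long, and has no active kinks. Conversely, let $C$ be a core with $m$ active slots. The polygons with core $C$ are obtained by switching an arbitrary subset of these slots. So the number of them with length $n$ is
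\[ F(n,C)=\binom mk,\qquad\mbox{where } k=(n-|C|)/2, \]
and each of them has $k$ active kinks and $u=m-k$ active slots. As for the 2-core in~\cite{mcd12}, the ratios for a fixed core are explicit:
\[ \frac{F(n+2,C)}{F(n,C)}=X:=\frac{u}{k+1},\qquad
   \frac{F(n+4,C)}{F(n,C)}=Y:=\frac{u(u-1)}{(k+1)(k+2)}. \]
Sum over the cores of type $K$ with $|C|\leq n$, for $n\geq12$. We find that the sum of $X$ over the $N_n$ polygons of length $n$ is the number of polygons of length $n+2$ with an active kink. Similarly the sum of $Y$ is the number of polygons of length $n+4$ with at least two active kinks.

\subsection{From the core to smoothness}

In~\cite{mcd12} the next step is to show that the size of the core is concentrated, using a growth constant for the cores. We have no such constant, and we use instead the second moment argument of Kesten~\cite{kesten}.

Choose $P$ uniformly from the $N_n$ polygons of length $n$, independently of the marks. Its translation class is uniform on $\cp_n(K)$. If $b(P)\geq\delta n$, then we can pick $\Omega(n)$ kinks of $P$ which avoid the origin and are so far apart that they are active independently. By part (a) and Chernoff's bound, there is a $\delta'>0$ with
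\begin{equation}\label{eqn.active}
\pr(k<\delta'n)=e^{-\Omega(n)}.
\end{equation}
Average the two sums above over the marks. Using~(\ref{eqn.active}) at length $n+2$, we get
\[ \E[X]=\rho_n-e^{-\Omega(n)} \quad\mbox{ and }\quad \E[Y]\leq\rho_n\rho_{n+2}. \]
Also
\[ X^2-Y=\frac{u(u+k+1)}{(k+1)^2(k+2)}. \]
This is always $O(n^2)$, and it is $O(1/n)$ when $k\geq\delta'n$. So $\E[X^2]\leq\E[Y]+O(1/n)$ by~(\ref{eqn.active}), and hence
\begin{equation}\label{eqn.var}
0\;\leq\;{\rm Var}(X)\;\leq\;\rho_n(\rho_{n+2}-\rho_n)+O(1/n).
\end{equation}
Since $\rho_n\geq1$, there is a constant $D$ such that $\rho_{n+2}\geq\rho_n-D/n$ for large $n$. This proves part (b).

Now suppose that $K$ has growth constant $\gamma$. Let $0<\eps<1$, and choose $0<\eta<1/2$ with $D\eta\leq\eps$. Let $n$ be large, and put $t=2\lfloor\eta n/2\rfloor$. Adding up at most $t/2$ of the inequalities just obtained, we see that
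\[ \rho_i\geq\rho_n-\eps \;\mbox{ for } n\leq i\leq n+t,\qquad
   \rho_i\leq\rho_n+\eps \;\mbox{ for } n-t\leq i\leq n. \]
Therefore
\[ N_{n+t}/N_n\geq(\rho_n-\eps)^{t/2} \quad\mbox{ and }\quad N_n/N_{n-t}\leq(\rho_n+\eps)^{t/2}. \]
But $\log N_i=i\log\gamma+o(i)$, so both left sides equal $(\gamma^2+o(1))^{t/2}$. Thus $|\rho_n-\gamma^2|\leq\eps+o(1)$. Hence $\rho_n\to\gamma^2$, and $K$ is smooth.

Finally, (\ref{eqn.var}) now gives ${\rm Var}(X)\to0$, so $X\to\gamma^2$ in probability. Given $P$, the variables $u$ and $k$ have means $qa(P)+O(1)$ and $qb(P)+O(1)$. Their variances are $O(n)$, since each is a sum of $O(n)$ indicators with bounded dependence. As $b(P)\geq\delta n$ with probability tending to~1, it follows that $X-a(P)/b(P)\to0$ in probability. This completes the proof of part (c).
\hspace*{\fill}$\Box$

\section{Proof of appearances results}
\label{sec.app}

\begin{proofof}{Theorem~\ref{thm.app}}
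We follow the scheme of the appearances theorems in~\cite{msw05,mcd12}. Let $N=\lceil c_0n^{2/3}\rceil$ as before, let $1\leq j\leq N$, and let $\cb$ be the set of $P\in\cp_n(K)$ with $\app_Q(P)\leq j$.

Since $Q$ is unknotted, attaching it preserves the type $K$. Each attachment is made within a bounded region, so it increases $\app_Q$ by at most a constant integer $C_3$. Thus~(\ref{eqn.count}) holds with $K'=K$ and $t=(C_3+1)j$. For large $n$, Lemma~\ref{lem.ratio} gives $p_{n+\ell j}(K)\leq A^{\ell j/2}p_n(K)$. Also $\binom Nj\geq(N/j)^j$ and $\binom tj\leq2^t$. Hence
\[ \frac{|\cb|}{p_n(K)}\leq\left(\frac{C_4\,j}{N}\right)^{j},
   \qquad\mbox{where } C_4=2^{C_3+1}C_1A^{\ell/2}. \]
Taking $j=\lfloor N/(2C_4)\rfloor$, which has order $n^{2/3}$, makes the right side at most $2^{-j}$.
\end{proofof}

\begin{proofof}{Corollary~\ref{cor.slip}}
Take an arc knotted as $J$ that runs from the bottom of a box to the top, prolong it by vertical segments at both ends, and thicken it to a narrow band. The boundary of the band is unknotted, since the band is a disc, and one side of the band passes through the box as a copy of the original arc. After rescaling we may realise this picture in the lattice. We obtain an unknotted polygon $Q$ containing a $J$-arc that avoids the lowest plane of $Q$.

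Make $Q$ into a pattern by taking an edge in its lowest plane as $e_*$. Then $Q^*$ is a $0$-arc containing a $J$-arc, so each appearance of $Q$ is a slipknot of type $J$. Now apply Theorem~\ref{thm.app} and the first part of Lemma~\ref{lem.limited}.
\end{proofof}

\section{Proof of the results comparing knot types}
\label{sec.compare}

\begin{proofof}{Theorem~\ref{thm.compare}}
Let $J$ be prime. By Lemmas~\ref{lem.prime} and~\ref{lem.ratio}, for large $n$
\[ p_n(K\# J)\;\geq\;\frac{c_J(n-\ell)^{2/3}}{f_J(K)+1}\,p_{n-\ell}(K)
   \;\geq\;\frac{c_J(n-\ell)^{2/3}}{(f_J(K)+1)A^{\ell/2}}\,p_n(K). \]
Apply this once for each prime factor of $L$.
\end{proofof}

\begin{proofof}{Theorem~\ref{thm.mode}}
Let $c_J$ and $\ell$ be as in Lemma~\ref{lem.prime}. Applying Lemma~\ref{lem.step} $\ell/2$ times gives
\[ p_n(K)\leq A^{\ell/2}p_{n-\ell}(K)+C_5\lambda^n \]
for all $K$ and all $n\geq\ell+4$, where $C_5$ does not depend on $K$. For large $n$ we have $p_n(K_n)\geq p_n(0)\geq2C_5\lambda^n$, and so $p_{n-\ell}(K_n)\geq p_n(K_n)/(2A^{\ell/2})$. By the choice of $K_n$ and Lemma~\ref{lem.prime},
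\[ p_n(K_n)\;\geq\;p_n(K_n\# J)\;\geq\;\frac{c_J(n-\ell)^{2/3}}{2A^{\ell/2}(f_J(K_n)+1)}\;p_n(K_n). \]
Dividing by $p_n(K_n)$ gives the result.
\end{proofof}

\section{Concluding remarks}
\label{sec.concluding}

We have fallen short of the knot entropy conjecture in two ways. First, we have no new upper bound on $p_n(K)$, and we have not shown that any non-trivial knot type has a growth constant. Theorem~\ref{thm.smooth} shows that for each $K$ the existence of a growth constant is equivalent to smoothness.

Second, the exponent $2/3$ in Theorems~\ref{thm.app} and~\ref{thm.compare} should be~1. The loss arises because we attach patterns only on the outside of a polygon. We have not excluded the possibility that a typical unknot is a compact globule, so tightly woven that no large cavity can be opened inside it. Is it true, for each fixed $R$, that almost every unknotted polygon has linearly many vertices touched by an empty ball of radius $R$? By the proof of Theorem~\ref{thm.compare}, this would give the conjectured lower bound of order $n\,p_n(0)$ on $p_n(J)$ for each prime $J$.

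Finally, our proof that kinks are plentiful is special to the cubic lattice. The lifting in Lemma~\ref{lem.mu0} beats $2+\sqrt5$ exactly when $\mu_2>(3+\sqrt5)/2=2.618\ldots$, so there is little to spare. A proof needing no numerical input might extend to other lattices, and to polygons weighted by their bends or contacts. We have also not treated Millett's conjecture for equilateral polygons in ${\mathbb R}^3$.

\begin{thebibliography}{99}

\bibitem{beaton24} N.~R.~Beaton, K.~Ishihara, M.~Atapour, J.~W.~Eng, M.~Vazquez, K.~Shimokawa and C.~E.~Soteros, A first proof of knot localization for polymers in a nanochannel, \emph{J. Phys. A} 57 (2024).

\bibitem{bcr08} E.~A.~Bender, E.~R.~Canfield and L.~B.~Richmond, Coefficients of functional compositions often grow smoothly, \emph{Electron. J. Combin.} 15 (2008), R21.

\bibitem{cdssu26} J.~Cantarella, T.~Deguchi, H.~Schumacher, C.~Shonkwiler and E.~Uehara, Random knotting in very long off-lattice self-avoiding polygons, arXiv:2601.04102.

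\bibitem{chapman} H.~Chapman, Slipknotting in random diagrams, arXiv preprint, 2018.

\bibitem{cg93} A.~R.~Conway and A.~J.~Guttmann, Lower bound on the connective constant for square lattice self-avoiding walks, \emph{J. Phys. A} 26 (1993), 3719--3724.

\bibitem{fs59} M.~E.~Fisher and M.~F.~Sykes, Excluded-volume problem and the Ising model of ferromagnetism, \emph{Phys. Rev.} 114 (1959), 45--58.

\bibitem{ham61} J.~M.~Hammersley, The number of polygons on a lattice, \emph{Proc. Cambridge Philos. Soc.} 57 (1961), 516--523.

\bibitem{jot26} E.~J.~Janse van Rensburg, E.~Orlandini and M.~C.~Tesi, Thermodynamics of confined knotted lattice polygons, arXiv:2603.07730.

\bibitem{jr08} E.~J.~Janse van Rensburg and A.~Rechnitzer, Atmospheres of polygons and knotted polygons, \emph{J. Phys. A} 41 (2008), 105002.

\bibitem{jensen04} I.~Jensen, Improved lower bounds on the connective constants for two-dimensional self-avoiding walks, \emph{J. Phys. A} 37 (2004), 11521--11529.

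\bibitem{kesten} H.~Kesten, On the number of self-avoiding walks, \emph{J. Math. Phys.} 4 (1963), 960--969.

\bibitem{lw49} L.~H.~Loomis and H.~Whitney, An inequality related to the isoperimetric inequality, \emph{Bull. Amer. Math. Soc.} 55 (1949), 961--962.

\bibitem{madras95} N.~Madras, A rigorous bound on the critical exponent for the number of lattice trees, animals, and polygons, \emph{J. Statist. Phys.} 78 (1995), 681--699.

\bibitem{madras99} N.~Madras, A pattern theorem for lattice clusters, \emph{Ann. Comb.} 3 (1999), 357--384.

\bibitem{ms93} N.~Madras and G.~Slade, \emph{The Self-Avoiding Walk}, Birkh\"auser, 1993.

\bibitem{mcd12} C.~McDiarmid, Random graphs from a weighted minor-closed class, arXiv preprint, October 2012; \emph{Electron. J. Combin.} 20 (2013).

\bibitem{msw05} C.~McDiarmid, A.~Steger and D.~J.~A.~Welsh, Random planar graphs, \emph{J. Combin. Theory Ser. B} 93 (2005), 187--205.

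\bibitem{millett} K.~C.~Millett, Knots, slipknots, and ephemeral knots in random walks and equilateral polygons, \emph{J. Knot Theory Ramifications} 19 (2010), 601--615.

\bibitem{ratio26} \emph{On the ratio limit theorem for lattice clusters}, arXiv:2612.09165.

\bibitem{otjw98} E.~Orlandini, M.~C.~Tesi, E.~J.~Janse van Rensburg and S.~G.~Whittington, Asymptotics of knotted lattice polygons, \emph{J. Phys. A} 31 (1998), 5953--5967.

\bibitem{pip89} N.~Pippenger, Knots in random walks, \emph{Discrete Appl. Math.} 25 (1989), 273--278.

\bibitem{schubert} H.~Schubert, Die eindeutige Zerlegbarkeit eines Knotens in Primknoten, \emph{S.-B. Heidelberger Akad. Wiss. Math.-Nat. Kl.} (1949), 57--104.

\bibitem{ssw92} C.~E.~Soteros, D.~W.~Sumners and S.~G.~Whittington, Entanglement complexity of graphs in $\Z^3$, \emph{Math. Proc. Cambridge Philos. Soc.} 111 (1992), 75--91.

\bibitem{sw88} D.~W.~Sumners and S.~G.~Whittington, Knots in self-avoiding walks, \emph{J. Phys. A} 21 (1988), 1689--1694.

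\end{thebibliography}

\end{document}
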